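\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,mathtools,hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Soap bubbles in convex containers]{Convexity and uniqueness of anisotropic soap bubbles in three-dimensional convex containers}
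\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a set of least perimeter among the subsets of given volume of a convex body in $\RR^3$ is convex, and is unique up to translations. This answers, in dimension three, a question of Stredulinsky and Ziemer, which is the hard-wall case of Almgren's problem on equilibrium crystals. The result holds for every elliptic surface tension, every container and every volume. We also identify the minimisers: each is the sum of a Wulff shape and the solution of a Minkowski problem with an obstacle. For arbitrary surface tensions, including crystalline ones, such sums exist and are minimisers.

The proof rests on a new sharp inequality for sets of finite perimeter, which interpolates between the inequalities of Wulff and Minkowski.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the shape of a soap bubble, or of a crystal, that is squeezed inside a convex container in $\RR^3$. We show that it is convex, that it is unique up to translations, and that it can be described through a Minkowski problem. As far as we know, convexity and uniqueness were open even for the Euclidean perimeter.

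These facts follow from a sharp isoperimetric inequality that takes into account the forces exerted by the walls.

\subsection{The classical case: motivation and previous results}
By Alexandrov's theorem \cite{Al}, a connected soap bubble on which no external force acts is a ball. Quantitative versions of that theorem describe the equilibria of capillarity energies when the forces are weak, see \cite{CM}. When the forces are strong the bubble is far from round, and one asks how much of the rigidity survives.

The basic model is confinement. Given a convex body $C\subset\RR^N$ and a number $0<m<|C|$, one minimises the whole perimeter of $E$ among the sets $E\subset C$ of volume $m$. If no ball of volume $m$ fits in $C$, a minimiser presses against the wall, and the rest of its boundary has constant mean curvature. The question, studied by Stredulinsky and Ziemer \cite{SZ}, is the following.
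\begin{center}
\emph{Is every minimiser convex?}
\end{center}

In the plane the answer is positive and the minimisers are explicit \cite{Be,SZ}. There, the convex hull of a connected set has no more perimeter than the set itself. This fails for $N\ge3$, where convexity was proved in three situations. Stredulinsky and Ziemer \cite{SZ} treated containers that touch a largest inscribed ball along a great circle. Rosales \cite{Ro} treated rotationally symmetric containers. Alter, Caselles and Chambolle \cite{ACC,AC} obtained convexity and uniqueness in any container, provided that $m$ is at least the volume of the Cheeger set of $C$. In that range the volume constraint can be dropped: the solution minimises $P(E)-\lambda|E|$ among all subsets of $C$, for a suitable $\lambda$. For smaller volumes this is no longer true.

\subsection{The anisotropic case}
The anisotropic version of Alexandrov's theorem is due to He, Li, Ma and Ge \cite{HLMG}. Its stability was studied in \cite{DMMN} and, with the optimal rate, by Gon\c calves da Silva and Poggesi \cite{GP}. These results concern sets that are close to Wulff shapes.

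Far from Wulff shapes, the guiding question is Almgren's: is a crystal that minimises the sum of its surface energy and of $\int_E g$, at fixed volume, convex whenever the potential $g$ is convex? Figalli and Maggi \cite{FM} proved this for small volumes and regular data. In the plane it follows, again for regular data, from the work of McCann \cite{Mc} and of De Philippis and Goldman \cite{DG}. The latter paper also proves connectedness in every dimension, and convexity when the volume is not prescribed. The container problem is the case in which $g=0$ in $C$ and $g=+\infty$ outside $C$.

\subsubsection{Main results}
A \emph{Finsler norm} is a convex, positively $1$-homogeneous function $H:\RR^3\to\RR$ that is positive away from the origin. It need not be even. It is the support function of a convex body $W$, its \emph{Wulff shape}. We call $H$ \emph{elliptic} if, as in \cite{GP}, it belongs to $C^{2,\alpha}_{\rm loc}(\RR^3\setminus\{0\})$ for some $\alpha\in(0,1)$ and $\na^2(H^2)$ is positive definite away from the origin. The Euclidean norm is elliptic.

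A set $E\subset\RR^3$ is \emph{admissible} if it is bounded and has finite perimeter and positive volume. Sets that differ by a null set are identified. We put
\[
P_H(E)\coloneqq\int_{\pa^*E}H(\nu)\,d\cH^2,\qquad h_E(\xi)\coloneqq\esssup_{x\in E}\,\lan x,\xi\ran ,
\]
where $\nu$ is the outer unit normal, and we write $\conv E$ for the convex body with support function $h_E$. The \emph{surface area measure} $S_L$ of a convex body $L$ is the image on $\Sp$ of the area of $\pa L$ under the Gauss map.

Our first theorem solves the problem
\begin{equation}\label{eq:problem}
\min\big\{P_H(E):\ E\subset C,\ |E|=m\big\}.
\end{equation}

\begin{thm}[Soap bubbles in a convex container]\label{thm:container}
Let $H$ be a Finsler norm, let $C\subset\RR^3$ be a convex body, and let $0<m<|C|$.
\begin{enumerate}[(i)]
\item There are $\rho>0$ and a convex body $L$ such that $K\coloneqq L+\rho W$ satisfies
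\begin{equation}\label{eq:structure}
K\subset C,\qquad |K|=m,\qquad S_L\ge\rho^2S_W\ \text{ on }\Sp,\qquad S_L=\rho^2S_W\ \text{ on }\{h_K<h_C\}.
\end{equation}
Every such $K$ is a minimiser of \eqref{eq:problem}.
\item If $H$ is elliptic, then every minimiser of \eqref{eq:problem} is a translate of $K$. In particular, the minimiser is convex and unique up to translations.
\end{enumerate}
\end{thm}

\begin{rem}
(i) Let $H$ be Euclidean. Then \eqref{eq:structure} says that the free boundary of $K$ is parallel, at distance $\rho$, to a surface of Gauss curvature $\rho^{-2}$. Its mean curvature is therefore $1/(2\rho)$, by Bonnet's classical observation. If $C$ is a cube, for instance, $L$ is the convex body whose surface area measure is $\rho^2\cH^2$ plus six equal atoms.

(ii) We make no claim in dimensions $N\ge4$, nor on Almgren's question for general convex potentials. If $H$ is not elliptic, we obtain a convex minimiser, but we do not prove that it is the only one.
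\end{rem}

Choosing $C=\conv E$ gives a three-dimensional substitute for the planar property of the convex hull.

\begin{cor}
Let $H$ be a Finsler norm and let $E\subset\RR^3$ be admissible. Then there is a convex body $K\subset\conv E$ with $|K|=|E|$ and $P_H(K)\le P_H(E)$. If $H$ is elliptic and $E$ is not convex, the inequality can be made strict.
\end{cor}

To state our second theorem, call a finite nonnegative measure $\mu$ on $\Sp$ \emph{balanced} if $\int\xi\,d\mu(\xi)=0$, and set
\[
\mu[E]\coloneqq\int_{\Sp}h_E\,d\mu .
\]
One may think of $\mu$ as a system of forces that press supporting planes against $E$, and of $\mu[E]$ as their potential energy.

\begin{thm}[A sharp Wulff-Minkowski inequality]\label{thm:inequality}
Let $H$ be a Finsler norm. Let $L\subset\RR^3$ be a convex body such that $\mu\coloneqq S_L-S_W\ge0$, and let $K\coloneqq L+W$. Then every admissible set $E$ satisfies
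\begin{equation}\label{eq:inequality}
2P_H(E)+\frac{\mu[E]^2}{\mu[K]}\ \ge\ 3\,|K|^{1/3}|E|^{2/3},
\end{equation}
where the fraction is omitted if $\mu=0$. Equality holds for $E=z+rK$, with $z\in\RR^3$ and $r>0$. If $H$ is elliptic, it holds for no other set.
\end{thm}

For $\mu=0$, the body $K$ is a translate of $2W$ and \eqref{eq:inequality} is Wulff's inequality. When $W$ shrinks to a point, \eqref{eq:inequality} becomes Minkowski's inequality \eqref{eq:Minkowski} below.

\begin{rem}[On the proof]
We minimise $(P_H(E)+\mu[E]^2)/|E|^{2/3}$. In this problem, unlike in \eqref{eq:problem}, dilations and parallel displacements are admissible. If a minimiser is not convex, we lower its energy by combining two variations.

The first moves $E$ towards its convex hull. Its normal speed $\si$ is the two-point function of De Philippis and Goldman \cite{DG}, who discovered that it is a subsolution of the Jacobi equation. Lemma \ref{lem:test} and Step 2 of Proposition \ref{prop:convex} adapt their argument.

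The second combines a dilation and a parallel displacement, as in the work of Barbosa and do Carmo, Wente and Palmer \cite{BdC,We,Pa} on stable closed surfaces. We use half of their distance, which is where Bonnet's parallel surface lies. With this choice, the interaction of the two variations is the integral of $\si$ against the Gauss curvature.

The key point is that this integral has a sign (Theorem \ref{thm:topological}). We prove this by counting critical points of height functions, a method that goes back to Chern and Lashof \cite{CL}.
\end{rem}

\subsection{Organisation of the paper}
Section \ref{sec:setting} collects the tools that we need from convex geometry and regularity theory. Section \ref{sec:identities} contains the variation formulas and the inequality for the Gauss curvature. Theorem \ref{thm:inequality} is proved in Section \ref{sec:inequality}, and Theorem \ref{thm:container} is deduced from it in Section \ref{sec:container}.

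\section{Setting and background results}\label{sec:setting}

\subsection{On Finsler norms and convex bodies}
If $f$ is positively $1$-homogeneous and twice differentiable at $\xi\in\Sp$, then $\na^2f(\xi)\xi=0$. We write $R_f(\xi)$ for the restriction of $\na^2f(\xi)$ to $\xi^\perp$. If $H$ is elliptic, then $R_H$ is positive definite and $\na H(\xi)\in\pa W$. Every Finsler norm is a limit of elliptic ones, uniformly on $\Sp$.

Convex bodies are compact and have nonempty interior. If $\mu$ is balanced, then $\mu[\,\cdot\,]$ is translation invariant, monotone, nonnegative, and linear with respect to Minkowski combinations. Moreover, $\mu[L]\ge r\mu(\Sp)$ if $L$ contains a ball of radius $r$.

The following facts can be found in \cite[Chapters 4, 5, 7, 8]{Sc}. The measure $S_L$ is defined for all compact convex sets, is balanced, and is weakly continuous in $L$. For $t\ge0$, the measure $S_{L+tM}$ is a quadratic polynomial in $t$, with constant term $S_L$ and leading coefficient $S_M$. A convex body is determined by $S_L$ up to translations. Minkowski's inequality reads
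\begin{equation}\label{eq:Minkowski}
S_L[M]\ge3\,|L|^{2/3}|M|^{1/3},\qquad\text{with}\qquad S_L[L]=3|L| .
\end{equation}
Convex bodies with volume bounded below and perimeter bounded above have bounded diameter, so they form a precompact family up to translations. Finally, a compact convex set $L$ with $S_L\ge\rho^2S_W$ for some $\rho>0$ has nonempty interior, since otherwise $S_L$ would be supported in two points.

\begin{lem}\label{lem:unique}
Let $H$ be a Finsler norm and let $\mu$ be balanced. Up to translations, there is at most one convex body $L$ such that
\begin{equation}\label{eq:L}
S_L=S_W+2\mu[L+W]\,\mu .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\mu\ne0$. Let $L_0,L_1$ be two solutions, and set $t_i\coloneqq2\mu[L_i+W]>0$. It suffices to show that $t_0=t_1$. Suppose that $t_0>t_1$, and put
\[
v_i\coloneqq|L_i|^{1/3},\qquad a_i\coloneqq\mu[L_i]/v_i,\qquad b_i\coloneqq S_W[L_i]/v_i .
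\]
By \eqref{eq:Minkowski},
\[
3v_0^2=b_0+t_0a_0\le b_1+t_0a_1,\qquad 3v_1^2=b_1+t_1a_1\le b_0+t_1a_0 .
\]
Adding these inequalities gives $a_0\le a_1$. The first one also gives $v_0^2\le(t_0/t_1)v_1^2$, and hence $v_0/t_0\le v_1/t_1$. Since $\mu[W]>0$, we reach the contradiction
\[
\frac12=\frac{a_0v_0+\mu[W]}{t_0}<\frac{a_1v_1+\mu[W]}{t_1}=\frac12 .\qedhere
\]
\end{proof}

\subsection{On regularity}
Besides linear elliptic theory \cite{GT}, we use two known results.

\smallskip
(R1) Let $H$ be elliptic and let $E\subset\RR^3$ be admissible. Suppose that, for some $\Lambda>0$, we have $P_H(E)\le P_H(F)+\Lambda|E\triangle F|$ for all bounded sets $F$ of finite perimeter. Then $E$ is an open set which, near each boundary point, is the subgraph of a $C^{1,\beta}$ function, for some $\beta>0$. This is the regularity theory of \cite{SSA,Bo}; see \cite{Fi1} for integrands of low regularity. In $\RR^N$ the singular set of a minimiser is $\cH^{N-3}$-negligible, so in $\RR^3$ there are no singular points.

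\smallskip
(R2) Let $u$ be a convex function on a disc in $\RR^2$ whose Monge-Amp\`ere measure has a positive, locally H\"older continuous density. Then $u$ is of class $C^2$. Indeed, $u$ is strictly convex by the Alexandrov-Heinz theorem, and Caffarelli's interior estimates apply; see \cite{Fi2}.

\section{Fundamental identities and an inequality for the Gauss curvature}\label{sec:identities}

In this section $H$ is elliptic and $E\subset\RR^3$ is a bounded open set with boundary $\Ga$ of class $C^{1,1}$. Integrals over $\Ga$ are taken with respect to $\cH^2$, and $D$ denotes the tangential differential. We set
\[
\nu_H\coloneqq\na H(\nu),\qquad A\coloneqq D\nu_H=R_H(\nu)D\nu,\qquad\ka\coloneqq\tr A,\qquad\psi\coloneqq x-\nu_H .
\]
At almost every point, $A$ is a diagonalisable endomorphism of the tangent plane with real eigenvalues, and $\ka/2$ is the anisotropic mean curvature.

A \emph{field} is a Lipschitz map $\Ga\to\RR^3$. We call a field $Z$ \emph{parallel} if $DZ$ takes values in the tangent plane, that is, if $(DZ)^T\nu=0$. Examples are $x$, $\nu_H$, $\psi$, and $\na f(\nu)$ for any smooth $1$-homogeneous $f$. For three fields we define
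\[
T(X,Y,Z)\coloneqq\int_\Ga\big\lan X,\ \pa_1Y\times\pa_2Z+\pa_1Z\times\pa_2Y\big\ran ,
\]
where $\pa_1,\pa_2$ are the derivatives along an orthonormal tangent basis with $e_1\times e_2=\nu$.

\begin{lem}\label{lem:T}
The trilinear form $T$ is symmetric. If $Y$ and $Z$ are parallel, then
\begin{equation}\label{eq:Tparallel}
T(X,Y,Z)=\int_\Ga\lan X,\nu\ran\,\big(\tr DY\,\tr DZ-\tr(DY\,DZ)\big).
\end{equation}
\end{lem}

\begin{proof}
Formula \eqref{eq:Tparallel} and the symmetry in $Y,Z$ hold pointwise. The difference $T(X,Y,Z)-T(Y,X,Z)$ is the integral of the differential of the $1$-form $\det(X,Y,dZ)$. It vanishes for restrictions of smooth maps by Stokes' theorem, and for all fields by approximation.
\end{proof}

Given a field $Y$, we extend it to a Lipschitz map on $\RR^3$ and set $E_s\coloneqq(\mathrm{id}+sY)(E)$ for small $|s|$. We also introduce the symmetric bilinear form
\[
\cQ(Y,Z)\coloneqq T(\psi,Y,Z)-\int_\Ga\big\lan R_H(\nu)(DY)^T\nu,\ (DZ)^T\nu\big\ran .
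\]

\begin{prop}[Fundamental identities]\label{prop:identities}
For every field $Y$, the functions $|E_s|$ and $P_H(E_s)$ are of class $C^2$ near $s=0$, and at $s=0$ we have
\begin{equation}\label{eq:variations}
\frac{d}{ds}|E_s|=\int_\Ga\lan Y,\nu\ran,\qquad\frac d{ds}P_H(E_s)=\int_\Ga\ka\lan Y,\nu\ran,\qquad\frac{d^2}{ds^2}\big(|E_s|-P_H(E_s)\big)=\cQ(Y,Y).
\end{equation}
Moreover,
\begin{align}
\cQ(Y,\psi)&=2\int_\Ga\lan Y,\nu\ran\,(1-\ka+\det A),\label{eq:QYpsi}\\
\cQ(\psi,\psi)&=2\int_\Ga\lan\psi,\nu\ran(1-\ka)+\int_\Ga H(\nu)\big(\ka(1-\ka)+\tr(A^2)\big).\label{eq:Qpsipsi}
\end{align}
If $Z$ is parallel and $\zeta:\Ga\to\RR$ is Lipschitz, then
\begin{equation}\label{eq:cutoff}
\cQ(\zeta Z,\zeta Z)=\int_\Ga\zeta^2\lan Z,\nu\ran\big((1-\ka)\tr DZ+\tr(A\,DZ)\big)-\int_\Ga\lan Z,\nu\ran^2\lan R_H(\nu)D\zeta,D\zeta\ran .
\end{equation}
\end{prop}

\begin{proof}
Let $X=x+sY$ and $n\coloneqq\pa_1Y\times e_2+e_1\times\pa_2Y$. By the divergence theorem and the area formula,
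\[
|E_s|=\tfrac16T(X,X,X),\qquad P_H(E_s)=\int_\Ga H\big(\nu+sn+s^2\,\pa_1Y\times\pa_2Y\big).
\]
The first two derivatives of the volume at $s=0$ are $\frac12T(Y,x,x)$ and $T(x,Y,Y)$. Those of the perimeter are
\[
T(\nu_H,x,Y)=T(Y,\nu_H,x)\qquad\text{and}\qquad T(\nu_H,Y,Y)+\int_\Ga\lan\na^2H(\nu)n,n\ran .
\]
The tangential part of $n$ is $-(DY)^T\nu$. Together with \eqref{eq:Tparallel}, this proves \eqref{eq:variations}.

Since $D\psi=I-A$, for every parallel $Z$ we have
\begin{equation}\label{eq:Qparallel}
\cQ(Y,Z)=T(Y,\psi,Z)=\int_\Ga\lan Y,\nu\ran\big((1-\ka)\tr DZ+\tr(A\,DZ)\big).
\end{equation}
For $Z=\psi$ the last bracket equals $2\det(I-A)$, which gives \eqref{eq:QYpsi}. Then \eqref{eq:Qpsipsi} follows, because
\[
2\int_\Ga\lan\psi,\nu\ran\det A=T(\psi,\nu_H,\nu_H)=T(\nu_H,\psi,\nu_H)=\int_\Ga H(\nu)\big(\ka(1-\ka)+\tr(A^2)\big).
\]
Finally, the integrands of $T(\psi,\zeta Z,\zeta Z)$ and $T(\psi,\zeta^2Z,Z)$ coincide, and $(D(\zeta Z))^T\nu=\lan Z,\nu\ran D\zeta$. Hence \eqref{eq:cutoff} follows from \eqref{eq:Qparallel} with $Y=\zeta^2Z$.
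\end{proof}

For a bounded open set $G$ with $C^{1,1}$ boundary, the two-point function of \cite{DG} is
\[
\si_G(x)\coloneqq h_G(\nu(x))-\lan x,\nu(x)\ran=\max_{y\in\overline G}\,\lan y-x,\nu(x)\ran,\qquad x\in\pa G .
\]
It is Lipschitz and nonnegative, and it vanishes exactly on $\pa G\cap\pa(\conv G)$. In particular, $\si_G\equiv0$ if and only if $G$ is convex.

\begin{thm}[An inequality for the Gauss curvature]\label{thm:topological}
Let $G\subset\RR^3$ be a bounded connected open set with $C^{1,1}$ boundary, and suppose that $\ka\ge0$ almost everywhere on $\pa G$. Then
\[
\int_{\pa G}\si_G\,\det A\le0 .
\]
\end{thm}

\begin{proof}
Let $k_1\le k_2$ be the eigenvalues of $D\nu$, and let $f\coloneqq\det R_H>0$. The assumption $\ka\ge0$ forces $k_2\ge0$, so that $\det A=f(\nu)\,k_1k_2^+$. It is therefore enough to prove that
\begin{equation}\label{eq:topological}
\int_{\pa G}f(\nu)\,\si_G\,k_1k_2^+\le0
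\end{equation}
for every bounded connected open set with $C^{1,1}$ boundary, with no assumption on its curvature.

We may assume that $\pa G$ is smooth. Indeed, $\pa G$ is the graph of a $C^{1,1}$ function over a smooth closed surface, along a smooth transversal vector field. We approximate that function by smooth ones in $C^1$ and in $W^{2,2}$. The integrand in \eqref{eq:topological} is continuous and grows quadratically in the second derivatives, so the integrals converge.

By Sard's theorem, for almost every $\xi\in\Sp$ the height $\lan x,\xi\ran$ is a Morse function on $\pa G$. Fix such a $\xi$. Among the finitely many points at which $\nu=\xi$, call \emph{peaks} those with $k_1>0$, and \emph{passes} those with $k_1<0<k_2$. Let
\[
G_t\coloneqq\overline G\cap\{\lan x,\xi\ran\ge t\}.
\]
The height has no critical points in $G$. By Morse theory for manifolds with boundary \cite{Br}, as $t$ decreases the homotopy type of $G_t$ changes only at the points where $\nu=\xi$. At each of them one cell is attached, and its dimension is the number of negative principal curvatures. Thus a peak adds one connected component, a pass removes at most one, and the remaining points leave the number of components unchanged.

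Let $t<h_G(\xi)$ be a regular value, and let $p(t)$ and $q(t)$ be the numbers of peaks and passes of height less than $t$. The set $G_t$ has at least one component and $\overline G$ has exactly one. Hence $1\ge1+p(t)-q(t)$, that is, $p(t)\le q(t)$. Integrating over $t<h_G(\xi)$, we obtain
\[
\sum_{x\text{ peak}}\si_G(x)\le\sum_{x\text{ pass}}\si_G(x).
\]
We multiply by $f(\xi)$ and integrate over $\Sp$. The area formula for the Gauss map then gives \eqref{eq:topological}.
\end{proof}

\section{Proof of Theorem \ref{thm:inequality}}\label{sec:inequality}

For a balanced measure $\mu$ we set
\[
\cF_\mu(F)\coloneqq P_H(F)+\mu[F]^2 .
\]
The ratio $\cF_\mu(F)/|F|^{2/3}$ is invariant under translations and dilations, and its infimum over admissible sets is positive by the isoperimetric inequality. If the infimum is attained, we can dilate a minimiser $E$ so that
\begin{equation}\label{eq:extremal}
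\cF_\mu(F)\ge\tfrac32|E|^{1/3}|F|^{2/3}\quad\text{for all admissible $F$, with equality for }F=E .
\end{equation}
An admissible set $E$ satisfying \eqref{eq:extremal} will be called \emph{extremal}.

Until the end of the proof of Proposition \ref{prop:convex}, $H$ is elliptic, $\mu$ is balanced and $E$ is extremal. We write
\[
\Ga\coloneqq\pa E,\qquad K\coloneqq\conv E,\qquad\Ga_0\coloneqq\Ga\setminus\pa K,\qquad M\coloneqq\mu[E].
\]

\begin{lem}\label{lem:regularity}
The set $E$ is open, with boundary of class $C^{1,1}$. We have $0\le\ka\le1$ almost everywhere on $\Ga$, and $\ka=1$ on $\Ga_0$. Moreover,
\begin{equation}\label{eq:EL}
\int_\Ga f(\nu)\,(1-\ka)=2M\int_{\Sp}f\,d\mu\qquad\text{for all }f\in C(\Sp).
\end{equation}
\end{lem}

\begin{proof}
If $F\subset K$, then $\mu[F]\le M$, and \eqref{eq:extremal} gives
\begin{equation}\label{eq:inside}
P_H(F)-P_H(E)\ge\tfrac32|E|^{1/3}\big(|F|^{2/3}-|E|^{2/3}\big).
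\end{equation}
Intersecting with a convex set does not increase $P_H$. Applying \eqref{eq:inside} to $F\cap K$, we find that every bounded set $F$ of finite perimeter satisfies
\begin{equation}\label{eq:almost}
P_H(E)\le P_H(F)+\tfrac32|E\setminus F| .
\end{equation}
By (R1), after a rotation $E$ is locally the subgraph of a function $w\in C^{1,\beta}$ of two variables. Define the distribution
\[
\ka\coloneqq\sum_{i=1}^2\pa_i\big[H_{\xi_i}(-\na w,1)\big].
\]
Outward variations in \eqref{eq:almost} give $\ka\ge0$, and inward variations in \eqref{eq:inside} give $\ka\le1$. On $\Ga_0$, variations of both signs are allowed in \eqref{eq:inside}, so $\ka=1$ there. By difference quotients and $L^q$ estimates, $w\in W^{2,q}_{\rm loc}$ for all $q<\infty$, and
\[
-\sum_{i,j=1}^2a_{ij}\,\pa_{ij}w=\ka,\qquad a_{ij}\coloneqq H_{\xi_i\xi_j}(-\na w,1).
\]
The coefficients are H\"older continuous and uniformly elliptic, and $\ka=\tr A$ almost everywhere.

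Let $\Sigma$ be the closed set of points $y$ such that $(y,w(y))\in\pa K$. At almost every point of $\Sigma$ we have $\na^2w\le0$, so the equation bounds $|\na^2w|$ there. Now let $y$ be at a small distance $r>0$ from $\Sigma$, and let $y_0\in\Sigma$ be a nearest point. If $\ell$ is the affine function tangent to $w$ at $y_0$, then $v\coloneqq\ell-w$ is nonnegative, vanishes at $y_0$, and solves $\sum a_{ij}\pa_{ij}v=\ka$. Harnack's inequality \cite[Theorems 9.20 and 9.22]{GT} gives $v\le cr^2$ in $B_{2r}(y_0)$. In $B_r(y)$ we have $\ka=1$, so Schauder's estimates give $|\na^2w(y)|\le c$, with $c$ independent of $r$. Hence $\Ga$ is of class $C^{1,1}$.

It suffices to prove \eqref{eq:EL} for smooth $f$, which we extend $1$-homogeneously. Let $Y=\na f(\nu)$, so that $\lan Y,\nu\ran=f(\nu)$. At every maximum point of $\lan x,\xi\ran$ on $\Ga$ we have $\nu=\xi$, and thus $\lan Y,\xi\ran=f(\xi)$. Therefore
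\[
h_{E_s}(\xi)=\max_{x\in\Ga}\,\lan x+sY(x),\xi\ran=h_E(\xi)+sf(\xi)+o(s),
\]
and the difference quotients are uniformly bounded. We now differentiate \eqref{eq:extremal} along $E_s$ and use \eqref{eq:variations}.
\end{proof}

It follows that $E$ has finitely many connected components $E_1,\dots,E_k$, with pairwise disjoint closures. The next lemma transfers the bound $\ka\le1$ to convex hulls.

\begin{lem}\label{lem:hull}
Let $G$ be either $E$ or one of its components. There are smooth $1$-homogeneous functions $h_j$, converging to $h_G$ uniformly on $\Sp$, and numbers $\ve_j\downarrow0$, such that $R_j\coloneqq R_{h_j}$ satisfies
\begin{equation}\label{eq:hull}
R_j>0\qquad\text{and}\qquad\tr(R_HR_j^{-1})\le1+\ve_j\qquad\text{on }\Sp .
\end{equation}
Moreover, $h_G-H$ is convex.
\end{lem}

\begin{proof}
The Gauss map $\nu$ is Lipschitz, so it maps null sets to null sets. Hence almost every $\xi\in\Sp$ has the following two properties. First, $\nu$ is differentiable and $\ka\le1$ at all points of $\nu^{-1}(\xi)$. Second, the subdifferential of the convex function $h_G$ is differentiable at $\xi$.

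Fix such a $\xi$, and let $x=\na h_G(\xi)\in\pa G$. For $\xi'\in\Sp$, choose a maximum point $x'\in\pa G$ of $\lan\cdot,\xi'\ran$. Then
\[
\nu(x')=\xi',\qquad x'-x=\na^2h_G(\xi)(\xi'-\xi)+o(|\xi'-\xi|).
\]
It follows that $D\nu(x)R_{h_G}(\xi)=I$. Thus $R_{h_G}(\xi)>0$ and $\tr(R_HR_{h_G}^{-1})(\xi)=\ka(x)\le1$.

Let $\varphi_j$ be smooth probability densities on $SO(3)$ whose supports shrink to the identity, and put
\[
h_j(\xi)\coloneqq\int h_G(O\xi)\,\varphi_j(O)\,dO .
\]
These functions are smooth away from the origin and converge to $h_G$. The singular part of the Hessian of $h_G$ is nonnegative, so for almost every $\xi$
\[
R_j(\xi)\ge\int O^TR_{h_G}(O\xi)\,O\,\varphi_j(O)\,dO .
\]
Since $R_H$ is continuous and positive definite, there are $\ve_j\downarrow0$ such that $R_H(\xi)\le(1+\ve_j)\,O^TR_H(O\xi)\,O$ on the support of $\varphi_j$. The function $R\mapsto\tr(R_H(\xi)R^{-1})$ is convex and decreasing on positive definite matrices. Jensen's inequality gives \eqref{eq:hull} almost everywhere. In particular $(1+\ve_j)R_j\ge R_H$, and by continuity \eqref{eq:hull} holds everywhere.

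Finally, the functions $(1+\ve_j)h_j-H$ are convex, and so is their limit.
\end{proof}

\begin{lem}\label{lem:stability}
We have $\int_\Ga\lan\psi,\nu\ran>0$. Let $Y$ be a field with compact support in $\Ga_0$, and suppose that
\[
t\coloneqq\frac{\int_\Ga\lan Y,\nu\ran}{\int_\Ga\lan\psi,\nu\ran}\ge0 .
\]
Then
\begin{equation}\label{eq:stability}
\cQ(Y,Y)-4t\int_\Ga\lan Y,\nu\ran\det A+t^2\int_\Ga H(\nu)\tr(A^2)\le0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:extremal} we have $P_H(E)\le\frac32|E|$, so $\int_\Ga\lan\psi,\nu\ran=3|E|-P_H(E)>0$.

Put $M'\coloneqq M-\mu[W]$. By Lemma \ref{lem:hull}, $h_K-H$ is a support function, and hence $0\le M'\le M$. On $\Ga\setminus\Ga_0$ we have $\lan\psi,\nu\ran=(h_K-H)(\nu)$, while $\ka=1$ on $\Ga_0$. So \eqref{eq:EL} yields
\begin{equation}\label{eq:MM}
\int_\Ga\lan\psi,\nu\ran(1-\ka)=2MM' .
\end{equation}

We deform $E$ by the field $Y-t\psi$. For small $s\ge0$ and $x\in\Ga$,
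\[
x+s(Y-t\psi)=(1-st)\Big(x+\frac{s}{1-st}\,Y\Big)+st\,\nu_H\ \in\ (1-st)K+st\,W,
\]
because $Y$ is supported in the interior of $K$. Thus $\mu[E_s]\le M-stM'$. By \eqref{eq:extremal}, the function
\[
g(s)\coloneqq P_H(E_s)+(M-stM')^2-\tfrac32|E|^{1/3}|E_s|^{2/3}
\]
is nonnegative for small $s\ge0$, and $g(0)=0$. By \eqref{eq:variations} and \eqref{eq:MM}, we also have $g'(0)=0$. Hence $g''(0)\ge0$. The first variation of the volume vanishes by the choice of $t$, so this means that
\[
\cQ(Y,Y)-2t\,\cQ(Y,\psi)+t^2\cQ(\psi,\psi)\le2t^2M'^2 .
\]
By \eqref{eq:QYpsi}, $\cQ(Y,\psi)=2\int_\Ga\lan Y,\nu\ran\det A$. By \eqref{eq:Qpsipsi} and \eqref{eq:MM},
\[
\cQ(\psi,\psi)\ge4MM'+\int_\Ga H(\nu)\tr(A^2).
\]
Since $4MM'\ge2M'^2$, we obtain \eqref{eq:stability}.
\end{proof}

\begin{lem}\label{lem:test}
Let $E_i$ be a component of $E$, and let $G$ be either $E_i$ or $E$. Define $\si\coloneqq\si_G$ on $\pa E_i$ and $\si\coloneqq0$ on the rest of $\Ga$. With $R_j$ as in Lemma \ref{lem:hull}, set
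\[
\Theta_j\coloneqq\big|R_j(\nu)^{-1/2}\big(R_j(\nu)D\nu-I\big)R_H(\nu)^{1/2}\big|^2\ge0,
\]
where $|\cdot|$ is the Hilbert-Schmidt norm. Then there are numbers $\eta_j\to0$ and fields $Y_j$, with compact support in $\pa E_i\cap\Ga_0$, such that $\lan Y_j,\nu\ran\ge0$, $\lan Y_j,\nu\ran\to\si$ uniformly, and
\begin{equation}\label{eq:test}
\cQ(Y_j,Y_j)\ge\frac12\int_{\{\si>2\eta_j\}}\si\,\Theta_j-o(1).
\end{equation}
\end{lem}

\begin{proof}
Define
\[
\eta_j\coloneqq\frac1j+2\max_{\Sp}|h_j-h_G|,\qquad\zeta_j\coloneqq\min\Big\{1,\Big(\frac{\si}{\eta_j}-1\Big)^+\Big\},\qquad Z_j\coloneqq\na h_j(\nu)-x,
\]
and let $Y_j\coloneqq\zeta_jZ_j$. This field is supported in $\{\si\ge\eta_j\}$, which is a compact subset of $\pa E_i\cap\Ga_0$. On $\pa E_i$ we have $|\lan Z_j,\nu\ran-\si|\le\eta_j/2$. Hence $\si/2\le\lan Z_j,\nu\ran\le2\si$ on the support of $\zeta_j$, and the claims about $\lan Y_j,\nu\ran$ follow.

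The field $Z_j$ is parallel, with $DZ_j=R_jD\nu-I$. Expanding the square gives
\[
\Theta_j=\tr(R_H\,D\nu\,R_j\,D\nu)-2\ka+\tr(R_HR_j^{-1}).
\]
On $\Ga_0$, where $\ka=1$, we deduce from \eqref{eq:hull} that
\[
\tr(A\,DZ_j)=\Theta_j+1-\tr(R_HR_j^{-1})\ge\Theta_j-\ve_j .
\]
We insert this in \eqref{eq:cutoff}. Since $\si$ is Lipschitz, the last integral in \eqref{eq:cutoff} is at most a constant times $\cH^2(\{0<\si<2\eta_j\})$, which tends to zero. This proves \eqref{eq:test}.
\end{proof}

\begin{prop}\label{prop:convex}
The extremal set $E$ is convex, and $\overline E=L+W$ for a convex body $L$ that satisfies \eqref{eq:L}.
\end{prop}

\begin{proof}
\textbf{Step 1:} every component $E_i$ is convex.

We apply \eqref{eq:stability} to the fields $Y_j$ of Lemma \ref{lem:test} with $G=E_i$, and let $j\to\infty$. By \eqref{eq:test} we have $\liminf\cQ(Y_j,Y_j)\ge0$, and therefore
\[
t^2\int_\Ga H(\nu)\tr(A^2)\le4t\int_{\pa E_i}\si_{E_i}\det A,\qquad\text{where}\quad t=\frac{\int_{\pa E_i}\si_{E_i}}{\int_\Ga\lan\psi,\nu\ran}\ge0 .
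\]
The right-hand side is nonpositive by Theorem \ref{thm:topological}. The integral on the left is positive, since $\nu$ is not locally constant. Hence $t=0$, so $\si_{E_i}\equiv0$ and $E_i$ is convex.

By Lemma \ref{lem:hull}, $\overline{E_i}=L_i+W$ for a compact convex set $L_i$. For small $s\ge0$, the map $x+s\nu_H$ parametrises the boundary of $L_i+(1+s)W$ and preserves the normal. Thus, for $f\in C(\Sp)$,
\[
\int_{\Sp}f\,dS_{L_i+(1+s)W}=\int_{\pa E_i}f(\nu)\,(1+s\ka+s^2\det A).
\]
Both sides are polynomials in $s$. Comparing their leading coefficients and their values at $s=-1$, we find
\begin{equation}\label{eq:Li}
\int_{\Sp}f\,dS_{L_i}=\int_{\Sp}f\,dS_W+\int_{\pa E_i}f(\nu)\,(1-\ka).
\end{equation}
If $E$ is connected, \eqref{eq:Li} and \eqref{eq:EL} give \eqref{eq:L}.

\smallskip
\textbf{Step 2:} $E$ is connected.

Suppose that $k\ge2$. At most one of the sets $\pa E_i\cap\Ga_0$ carries a compactly supported field $Y$ with $\cQ(Y,Y)>0$. Otherwise, a nontrivial linear combination $Y$ of two such fields would satisfy $\int_\Ga\lan Y,\nu\ran=0$ and $\cQ(Y,Y)>0$, against \eqref{eq:stability}. So we may assume that $\cQ(Y,Y)\le0$ for all fields with compact support in $\pa E_1\cap\Ga_0$. Lemma \ref{lem:test} with $i=1$ and $G=E$ then shows that
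\begin{equation}\label{eq:Theta}
\Theta_j\to0\qquad\text{in }L^1_{\rm loc}(\pa E_1\cap\Ga_0).
\end{equation}

Let $h\coloneqq h_{E_1}$ and $U\coloneqq\{\xi\in\Sp:\ h_K(\xi)>h(\xi)\}$. The set $U$ is open and nonempty. Since $E_1$ is convex, a point of $\pa E_1$ belongs to $\Ga_0$ exactly when its normal lies in $U$. By \eqref{eq:Li}, $S_{L_1}=S_W$ on $U$. Consequently, on the plane tangent to $\Sp$ at a point of $U$, the restrictions of $h_{L_1}$ and $H$ have the same Monge-Amp\`ere measure near that point. By (R2), $h=h_{L_1}+H$ is of class $C^2$ on $U$, and $R_h\ge R_H>0$ there. Hence $\na h:U\to\pa E_1\cap\Ga_0$ is a $C^1$ diffeomorphism with inverse $\nu$, and $D\nu=R_h^{-1}$.

Now \eqref{eq:Theta} says that $R_j^{-1/2}(R_j-R_h)\to0$ in $L^2_{\rm loc}(U)$. The integrals $\int_{\Sp}\tr R_j=2\int_{\Sp}h_j$ are bounded, so the Cauchy-Schwarz inequality gives $R_j\to R_h$ in $L^1_{\rm loc}(U)$. Thus $h_K-h$ has zero distributional Hessian on the cone over $U$.

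On a component $U'$ of $U$ we therefore have $h_K-h=\lan a,\cdot\ran$ for some $a\ne0$. This function is positive on $U'$ and vanishes on $\pa U'$, so $U'$ is the hemisphere $\{\lan a,\cdot\ran>0\}$. Hence $U$ is one hemisphere or the union of two opposite ones. In both cases
\[
K=\overline{E_1}+J
\]
for a segment $J$ containing the origin.

Since $E_2\subset K$, there is $z\in J$ such that $\overline{E_1}+z$ meets the closure of $E\setminus E_1$. Choose such a $z$ of least norm, and set
\[
E'\coloneqq(E_1+z)\cup E_2\cup\dots\cup E_k .
\]
These open sets are pairwise disjoint and contained in $K$. So $|E'|=|E|$, $P_H(E')\le P_H(E)$ and $\mu[E']\le M$, and $E'$ is extremal as well. At a point $x_0$ where $\overline{E_1}+z$ touches another component, $E'$ has density one. By Lemma \ref{lem:regularity} applied to $E'$, the set $E'$ contains a neighbourhood of $x_0$, up to a null set. The part of $\pa E_1+z$ in that neighbourhood does not contribute to $P_H(E')$. Hence $P_H(E')<P_H(E)$, which contradicts \eqref{eq:extremal}.
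\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inequality}]
\textbf{Step 1:} if $H$ is elliptic, an extremal set exists for every balanced $\mu$.

Let $\mu_j\coloneqq\mu+\frac1j\cH^2|_{\Sp}$. For fixed $j$, the quantity $\mu_j[F]$ controls the diameter of $\conv F$. Hence a minimising sequence for $\cF_{\mu_j}$ among sets of unit volume lies, after translations, in a fixed ball, and a subsequence converges in $L^1$. Both $P_H(F)$ and $h_F(\xi)$ are lower semicontinuous under this convergence. By Fatou's lemma, the limit is a minimiser $K_j$, and it is convex by Proposition \ref{prop:convex}.

The perimeters of the $K_j$ are bounded. So, up to translations and a subsequence, they converge to a convex body $K_\infty$ of unit volume. For every admissible $F$ of unit volume,
\[
\cF_\mu(K_\infty)=\lim\cF_{\mu_j}(K_j)\le\lim\cF_{\mu_j}(F)=\cF_\mu(F).
\]
Thus a dilation of $K_\infty$ is extremal.

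\smallskip
\textbf{Step 2:} the elliptic case.

Let $L$, $K$ and $\mu$ be as in the statement of the theorem. Put $\bar\mu\coloneqq\mu/\sqrt{2\mu[K]}$, with $\bar\mu\coloneqq0$ if $\mu=0$. Then $L$ solves \eqref{eq:L} for the measure $\bar\mu$, and the left-hand side of \eqref{eq:inequality} equals $2\cF_{\bar\mu}(E)$. By Step 1, Proposition \ref{prop:convex} and Lemma \ref{lem:unique}, the extremal sets for $\bar\mu$ are exactly the translates of $K$. So \eqref{eq:extremal} gives \eqref{eq:inequality}, together with its equality cases.

\smallskip
\textbf{Step 3:} the general case.

Let $\bar\mu$ be as in Step 2, and let $H_j\to H$ be elliptic Finsler norms, with Wulff shapes $W_j$. Let $K_j=L_j+W_j$ be extremal for $H_j$ and $\bar\mu$. We have $|K_j|\ge|W_j|$. Testing \eqref{eq:extremal} with a fixed ball bounds $|K_j|$ from above, and $P_{H_j}(K_j)\le\frac32|K_j|$. Hence, up to translations and a subsequence, the bodies $L_j$ converge.

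Their limit solves \eqref{eq:L} for $W$ and $\bar\mu$, so by Lemma \ref{lem:unique} it is a translate of $L$. Passing to the limit in \eqref{eq:extremal} gives \eqref{eq:inequality}, with equality for $K$ and hence for its homothetic copies.
\end{proof}

\section{Proof of Theorem \ref{thm:container}}\label{sec:container}

\begin{lem}\label{lem:translate}
Let $K$ and $C$ be convex bodies such that $\mu[K]\le\mu[C]$ for every balanced $\mu$. Then a translate of $K$ is contained in $C$.
\end{lem}

\begin{proof}
The function $z\mapsto\max_{\xi\in\Sp}\big(h_K(\xi)+\lan z,\xi\ran-h_C(\xi)\big)$ is convex and coercive. Let $d$ be its minimum. At a minimum point $z$, the origin lies in the convex hull of the maximising directions $\xi$. These directions therefore carry a balanced probability measure $\mu$, and $d=\mu[K]-\mu[C]\le0$. Hence $K+z\subset C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:container}]
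\textbf{Step 1:} minimality and uniqueness.

Let $K=L+\rho W$ satisfy \eqref{eq:structure}, and put $\mu\coloneqq S_L-\rho^2S_W$. Then $\mu[K]=\mu[C]$. If $E\subset C$ is admissible and $|E|=m$, we thus have $0\le\mu[E]\le\mu[K]$. Theorem \ref{thm:inequality}, applied to the norm $\rho H$, gives
\[
2\rho P_H(E)+\mu[K]\ \ge\ 3m\ =\ 2\rho P_H(K)+\mu[K].
\]
So $K$ is a minimiser of \eqref{eq:problem}. Any other minimiser is an equality case in \eqref{eq:inequality} and has volume $m$. If $H$ is elliptic, it is therefore a translate of $K$.

It remains to construct $K$.

\smallskip
\textbf{Step 2:} existence when $H$ is elliptic.

For balanced $\mu$, let $K_\mu$ be the minimiser of $\cF_\mu$ among the admissible sets with volume $m$ and barycentre at the origin. By the results of Section \ref{sec:inequality} and Lemma \ref{lem:unique}, it exists, is unique, and has the form
\begin{equation}\label{eq:Kmu}
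K_\mu=L+\rho W,\qquad S_L=\rho^2S_W+c\mu,\qquad\rho>0,\quad c\ge0 .
\end{equation}
Consider the function
\[
\Phi(\mu)\coloneqq\cF_\mu(K_\mu)-\mu[C]^2 .
\]
It is weakly upper semicontinuous, being an infimum of weakly continuous functions. Let $\theta\coloneqq(m/|C|)^{1/3}<1$. Comparison with $\theta C$ gives
\[
\Phi(\mu)\le\theta^2P_H(C)-(1-\theta^2)\mu[C]^2,
\]
which tends to $-\infty$ as $\mu(\Sp)\to\infty$. Hence $\Phi$ attains its maximum at some balanced $\mu$. Put $K\coloneqq K_\mu$.

Let $\mu'$ be either a balanced measure or $-\mu$, and let $K_s\coloneqq K_{\mu+s\mu'}$ for $0<s<1$. The perimeters of the $K_s$ are bounded, and each of their limits as $s\to0$ minimises $\cF_\mu$. By uniqueness, $K_s\to K$. Since $\cF_\mu(K)\le\cF_\mu(K_s)$, we have
\[
0\ge\Phi(\mu+s\mu')-\Phi(\mu)\ge2s\big(\mu[K_s]\,\mu'[K_s]-\mu[C]\,\mu'[C]\big)+s^2\big(\mu'[K_s]^2-\mu'[C]^2\big).
\]
If $\mu\ne0$, we divide by $s$ and let $s\to0$. The choices $\mu'=\pm\mu$ give $\mu[K]=\mu[C]>0$, and it follows that $\mu'[K]\le\mu'[C]$ for all balanced $\mu'$. If $\mu=0$, we divide by $s^2$ and obtain the same inequality.

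By Lemma \ref{lem:translate}, we may translate $K$ so that $K\subset C$. Since $\mu[K]=\mu[C]$, the measure $\mu$ vanishes on $\{h_K<h_C\}$. In view of \eqref{eq:Kmu}, this proves \eqref{eq:structure}.

\smallskip
\textbf{Step 3:} existence for an arbitrary Finsler norm.

Let $H_j\to H$ be elliptic, and let $K_j=L_j+\rho_jW_j\subset C$ be given by Step 2. Along a subsequence, $\rho_j\to\rho\ge0$ and $L_j\to L$. Then $K\coloneqq L+\rho W$ is contained in $C$ and has volume $m$. By weak continuity,
\[
S_L\ge\rho^2S_W\qquad\text{and}\qquad\int_{\Sp}(h_C-h_K)\,d(S_L-\rho^2S_W)=0 .
\]
If $\rho=0$, then $S_K[C]=S_K[K]=3m$, and \eqref{eq:Minkowski} gives $|C|\le m$, contrary to our assumption. Hence $\rho>0$, $L$ is a convex body, and \eqref{eq:structure} holds.
\end{proof}

\begin{thebibliography}{DMMN}

\bibitem[Al]{Al} A. D. Alexandrov, \emph{Uniqueness theorems for surfaces in the large. V}, Vestnik Leningrad Univ. 13 (1958), no. 19, 5--8.

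\bibitem[AC]{AC} F. Alter, V. Caselles, \emph{Uniqueness of the Cheeger set of a convex body}, Nonlinear Anal. 70 (2009), 32--44.

\bibitem[ACC]{ACC} F. Alter, V. Caselles, A. Chambolle, \emph{A characterization of convex calibrable sets in $\RR^N$}, Math. Ann. 332 (2005), 329--366.

\bibitem[BdC]{BdC} J. L. Barbosa, M. do Carmo, \emph{Stability of hypersurfaces with constant mean curvature}, Math. Z. 185 (1984), 339--353.

\bibitem[Be]{Be} A. S. Besicovitch, \emph{A variant of a classical isoperimetric problem}, Quart. J. Math. Oxford 20 (1949), 84--94.

\bibitem[Bo]{Bo} E. Bombieri, \emph{Regularity theory for almost minimal currents}, Arch. Ration. Mech. Anal. 78 (1982), 99--130.

\bibitem[Br]{Br} D. Braess, \emph{Morse-Theorie f\"ur berandete Mannigfaltigkeiten}, Math. Ann. 208 (1974), 133--148.

\bibitem[CL]{CL} S.-S. Chern, R. K. Lashof, \emph{On the total curvature of immersed manifolds}, Amer. J. Math. 79 (1957), 306--318.

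\bibitem[CM]{CM} G. Ciraolo, F. Maggi, \emph{On the shape of compact hypersurfaces with almost-constant mean curvature}, Comm. Pure Appl. Math. 70 (2017), 665--716.

\bibitem[DMMN]{DMMN} M. G. Delgadino, F. Maggi, C. Mihaila, R. Neumayer, \emph{Bubbling with $L^2$-almost constant mean curvature and an Alexandrov-type theorem for crystals}, Arch. Ration. Mech. Anal. 230 (2018), 1131--1177.

\bibitem[DG]{DG} G. De Philippis, M. Goldman, \emph{A two-point function approach to connectedness of drops in convex potentials}, Comm. Anal. Geom. 30 (2022), 815--841.

\bibitem[Fi1]{Fi1} A. Figalli, \emph{Regularity of codimension-$1$ minimizing currents under minimal assumptions on the integrand}, J. Differential Geom. 106 (2017), 371--391.

\bibitem[Fi2]{Fi2} A. Figalli, \emph{The Monge-Amp\`ere equation and its applications}, European Mathematical Society, Z\"urich, 2017.

\bibitem[FM]{FM} A. Figalli, F. Maggi, \emph{On the shape of liquid drops and crystals in the small mass regime}, Arch. Ration. Mech. Anal. 201 (2011), 143--207.

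\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem[GP]{GP} J. Gon\c calves da Silva, G. Poggesi, \emph{Optimal quantitative stability for the anisotropic Alexandrov soap bubble theorem and Heintze-Karcher inequality}, arXiv:2610.39365.

\bibitem[HLMG]{HLMG} Y. He, H. Li, H. Ma, J. Ge, \emph{Compact embedded hypersurfaces with constant higher order anisotropic mean curvatures}, Indiana Univ. Math. J. 58 (2009), 853--868.

\bibitem[Mc]{Mc} R. J. McCann, \emph{Equilibrium shapes for planar crystals in an external field}, Comm. Math. Phys. 195 (1998), 699--723.

\bibitem[Pa]{Pa} B. Palmer, \emph{Stability of the Wulff shape}, Proc. Amer. Math. Soc. 126 (1998), 3661--3667.

\bibitem[Ro]{Ro} C. Rosales, \emph{Isoperimetric regions in rotationally symmetric convex bodies}, Indiana Univ. Math. J. 52 (2003), 1201--1214.

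\bibitem[Sc]{Sc} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem[SSA]{SSA} R. Schoen, L. Simon, F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977), 217--265.

\bibitem[SZ]{SZ} E. Stredulinsky, W. P. Ziemer, \emph{Area minimizing sets subject to a volume constraint in a convex set}, J. Geom. Anal. 7 (1997), 653--677.

\bibitem[We]{We} H. C. Wente, \emph{A note on the stability theorem of J. L. Barbosa and M. do Carmo for closed surfaces of constant mean curvature}, Pacific J. Math. 147 (1991), 375--379.

\end{thebibliography}

\end{document}
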